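\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{{\cal L}}
\newcommand{\DD}{{\cal E}}
\newcommand{\ZZ}{{\cal Z}}
\newcommand{\tO}{\widetilde O}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Edwards-Anderson order parameter and the dynamical
transition in the mixed $p$-spin models.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
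We study two spin configurations coupled through time: $\sigma(0)$ is
drawn from the Gibbs measure of an Ising mixed $p$-spin model, and
$\sigma(t)$ is obtained from it by the Glauber dynamics. For every
temperature and external field we prove that, as $N\to\infty$ and then
$t\to\infty$, their overlap converges to the largest fixed point of an
explicit function built from the Parisi measure. For the pure $p$-spin
models this establishes the dynamical transition at the temperature
predicted by Kirkpatrick and Thirumalai. For the Sherrington-Kirkpatrick
model it shows that the dynamical order parameter of Edwards and Anderson
is the largest point in the support of the Parisi measure. We also show
that, throughout the spin glass phase of this model, the limit is
approached no faster than $t^{-1/2}$ in the sense of Laplace transforms.
\end{abstract}

\section{Introduction and main results.}

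The subject of this paper is a pair of configurations in a mean field
spin glass. The first is a sample from the Gibbs measure, and the second
is the state that the Glauber dynamics reaches from it after time $t$.
Our aim is to compute their overlap when the size of the system and then
$t$ go to infinity. This limit is the order parameter proposed by Edwards
and Anderson \cite{EA}. We first fix the model and the notation.

Take $P\geq2$, numbers $\beta_2,\ldots,\beta_P\geq0$ not all zero, and
$h\in\Reals$. For $\sigma\in\Sigma_N=\{-1,+1\}^N$ let
\begin{equation}
H_N(\sigma)=\sum_{p=2}^P\beta_p\Bigl(\frac{p!}{N^{p-1}}\Bigr)^{1/2}
\sum_{|I|=p}g_I\sigma_I+h\sum_{i\leq N}\sigma_i,
\label{Ham}
\end{equation}
where $I$ runs over subsets of $\{1,\ldots,N\}$,
$\sigma_I=\prod_{i\in I}\sigma_i$, and $g=(g_I)$ are independent standard
Gaussian variables. The covariance of $H_N$ is
$N\xi(R(\sigma,\sigma'))+O(1)$, where
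$$
\xi(x)=\sum_{p}\beta_p^2x^p,\qquad
R(\sigma,\sigma')=\frac{\sigma\cdot\sigma'}{N}.
$$
The Sherrington-Kirkpatrick (SK) model is the case $\xi(x)=\beta^2x^2/2$.
We write $\la\cdot\ra$ for the average with respect to the Gibbs measure
$G_N(\sigma)=Z_N^{-1}\exp H_N(\sigma)$.

In the Glauber dynamics each spin is resampled at rate one from its
conditional distribution under $G_N$. Let $(\sigma(t))_{t\geq0}$ be this
process with $\sigma(0)$ drawn from $G_N$, and define
\begin{equation}
C_N(t)=\e R(\sigma(0),\sigma(t)).
\label{CN}
\end{equation}
The symbol $\e$ averages over all the randomness. By reversibility,
$C_N(t)=\int e^{-\omega t}d\rho_N(\omega)$ for a probability measure
$\rho_N$ on $[0,\infty)$. In particular, $C_N$ is nonincreasing.

The answer will be expressed through the Parisi measure. Given a
probability measure $\mu$ on $[0,1]$, let $\Phi$ solve
\begin{equation}
\partial_s\Phi+\frac{\xi''(s)}{2}
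\bigl(\Phi_{xx}+\mu([0,s])\Phi_x^2\bigr)=0,\qquad \Phi(1,x)=\log\cosh x,
\label{PDE}
\end{equation}
and define
\begin{equation}
dX_s=\xi''(s)\mu([0,s])\Phi_x(s,X_s)\,ds+\xi''(s)^{1/2}dW_s,\quad X_0=h,
\qquad \Gamma(s)=\e\,\Phi_x(s,X_s)^2.
\label{Gamma}
\end{equation}
The function $\Phi(s,\cdot)$ is even and $0<\Phi_{xx}\leq1$. The function
$\Gamma$ is nondecreasing and $C^1$, and $\Gamma(1)<1$. We will use the
following known results.

\begin{proposition}\label{PropP}
(\cite{Tal, Pan14, AC, Chen, JT})
The free energy $N^{-1}\e\log Z_N$ converges to
$$
\min_\mu\Bigl(\log2+\Phi(0,h)-\frac12\int_0^1s\,\xi''(s)\mu([0,s])\,ds\Bigr),
$$
and the minimizer is unique. A measure $\mu$ is the minimizer if and only
if it is supported on the minimum points of
$q\mapsto\int_q^1\xi''(s)(\Gamma(s)-s)\,ds$. In that case $\Gamma(q)=q$ on
the support of $\mu$.
\end{proposition}

From now on $\mu$ is this minimizer, the Parisi measure, and
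\begin{equation}
q_*=\max\,\mathrm{supp}\,\mu,\qquad
q_d=\max\{q\in[0,1]:\Gamma(q)=q\}.
\label{qd}
\end{equation}
Thus $q_*\leq q_d<1$, and $\Gamma(q)<q$ for $q>q_d$. For $s\geq q_*$ we
have $\Phi_x(s,x)=\tanh x$, so $\Gamma(s)=\e\tanh^2X_s$. Our main result
holds with no condition on the temperature, the field or the mixture.

\begin{theorem}\label{Th1}
For every $t\geq0$, $R(\sigma(0),\sigma(t))-C_N(t)\to0$ in probability,
and
\begin{equation}
\lim_{t\to\infty}\liminf_{N\to\infty}C_N(t)
=\lim_{t\to\infty}\limsup_{N\to\infty}C_N(t)=q_d.
\label{main}
\end{equation}
\end{theorem}

In particular, we obtain the exact region in which the system forgets its
initial state in a time of order one. Throughout the paper $\gamma$ denotes
an independent standard Gaussian variable.

\begin{corollary}\label{Cor}
Let $h=0$ and $\Gamma_0(q)=\e\tanh^2(\xi'(q)+\gamma\,\xi'(q)^{1/2})$. The
limit (\ref{main}) is zero if and only if $\Gamma_0(q)<q$ for all
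$q\in(0,1]$. For $\xi(x)=\beta^2x^p/2$ with $p\geq3$, this holds exactly
for $\beta<\beta_d$, where $\beta_d$ is the smallest $\beta$ for which
$\Gamma_0$ has a positive fixed point. Moreover, $\mu=\delta_0$ for all
$\beta$ in a neighborhood of $\beta_d$.
\end{corollary}

So the order parameter jumps at a temperature where the free energy has no
singularity. This dynamical transition was predicted by Kirkpatrick and
Thirumalai \cite{KT}.

The usual static substitute for the pair $(\sigma(0),\sigma(t))$ is a
system of two configurations whose overlap is held fixed \cite{FPV, FP}.
Panchenko proved that the free energy of this coupled system has a limit,
characterized the limit by an Aizenman-Sims-Starr principle \cite{Pan05},
and later found its Parisi formula \cite{Pan18}. Ben Arous and Jagannath
\cite{BJ} used the coupled free energy to prove slow mixing. Such free
energies can show that the dynamics is trapped, but they do not show that
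it relaxes.

For Ising spins, a spectral gap is known at sufficiently high temperature
\cite{ABXY}, and for all $\beta<1$ in the SK model with $h=0$ \cite{OAI}.
Shattering is known for large $p$ \cite{GJK, ElA}, and limiting equations
for the dynamics are known for initial conditions independent of the
disorder \cite{Gr}. The closest results are for spherical models, where
the Langevin dynamics obeys closed equations \cite{BDG, DGM}, also when it
starts from the Gibbs measure \cite{DS}. To our knowledge, neither
$\beta_d$ for the Ising $p$-spin models nor the limit (\ref{main}) in the
spin glass phase of the SK model had been established.

Our proof does not derive equations for the dynamics. As in the scheme of
Aizenman, Sims and Starr \cite{ASS}, we compare systems with $N$ and $N+1$
spins, but we compare their Dirichlet forms instead of their free
energies. This gives two inequalities. One shows that the limit is at most
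$q_d$. The other shows that the Abel mean of $C_N$, which starts at $1$,
cannot cross $q_d$. The second is an analogue of the maximum theorem of
mode coupling theory \cite{GS}, and the relation between slow functions
and a cavity recursion has a precedent on sparse graphs \cite{MS}. To prove
concentration we use an observation of Aronow and Lopatto \cite{AL}: given
a Gibbs sample, the law of the disorder is log-concave. Boursier and
Mourrat \cite{BM} combined it with permutation symmetry in the presence of
a field, and we do the same.

Next, we show that in the SK model the dynamical and the static order
parameters agree, as expected since \cite{So, SZ}.

\begin{theorem}\label{Th2}
In the SK model, for all $\beta>0$ and $h\in\Reals$, the limit
(\ref{main}) equals $q_*$.
\end{theorem}

For $h\neq0$ the proof relies on an inequality of Lopatto \cite{Lo2}.
Sompolinsky and Zippelius \cite{SZ} also predicted that in the spin glass
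phase the limit is approached like $t^{-\nu}$ with $\nu\leq1/2$. Our last
result gives this bound on the exponent.

\begin{theorem}\label{Th3}
If $\Gamma'(q_d)=1$, then there is $c>0$ such that for all
$\lambda\in(0,1]$,
$$
\liminf_{N\to\infty}\int_0^\infty e^{-\lambda t}\bigl(C_N(t)-q_d\bigr)\,dt
\geq\frac{c}{\sqrt\lambda}.
$$
The hypothesis holds in the SK model whenever $\mu$ is not a point mass,
and in the pure $p$-spin model of Corollary \ref{Cor} at $\beta=\beta_d$.
\end{theorem}

\section{Proof of Theorem \ref{Th1}.}

Removing a spin changes the coefficients in (\ref{Ham}) slightly. We
therefore work along \emph{admissible sequences}: $N\to\infty$ along any
subsequence, and $\beta_p$ is replaced by $\beta_{p,N}\to\beta_p$. We write
$\xi_N$ for the corresponding polynomial, while $\xi$, $\mu$ and $\Gamma$
always refer to the limit. The letter $L$ stands for constants that do not
depend on $N$.

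Let $\sigma^{(j)}$ be $\sigma$ with the spin $j$ flipped, and let
$$
D_jf(\sigma)=f(\sigma^{(j)})-f(\sigma),\qquad
\partial_jf=-\tfrac12\sigma_jD_jf,\qquad \nabla f=(\partial_jf)_{j\leq N}.
$$
For a multilinear polynomial, $\partial_j$ is the ordinary partial
derivative. The local fields are $h_j=\partial_jH_N$, and the flip rates
are
$$
c_j=\tfrac12(1-\sigma_j\tanh h_j)=\bigl(1+\exp(-D_jH_N)\bigr)^{-1}.
$$
The generator and the Dirichlet form are
$$
\LL f=\sum_jc_jD_jf=\sum_j(\tanh h_j-\sigma_j)\partial_jf,\qquad
\DD(f)=-\la f\LL f\ra=\frac12\Bigl\la\sum_jc_j(D_jf)^2\Bigr\ra.
$$
Note that $\DD(\sigma_i)=\la\sech^2h_i\ra\leq1$. Let $P_t=e^{t\LL}$, and
let $m_t=m_t(\sigma)\in[-1,1]^N$ have coordinates $P_t\sigma_i$. By
reversibility, $\e\la m_s\cdot m_t\ra=NC_N(s+t)$. For fixed disorder, the
spectral theorem gives
\begin{equation}
\e\bigl[(f(\sigma(t))-f(\sigma(0)))^2\,\big|\,g\bigr]\leq2t\,\DD(f).
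\label{move}
\end{equation}
If $\sigma'$ is a Gibbs sample independent of the trajectory given $g$,
then (\ref{move}) with $f=R(\cdot,\sigma')$ and Jensen's inequality give
\begin{equation}
\e\Bigl(\frac{(m_t(\sigma(0))-\sigma(0))\cdot\sigma'}{N}\Bigr)^2\leq
\e\Bigl(\frac{(\sigma(t)-\sigma(0))\cdot\sigma'}{N}\Bigr)^2\leq\frac{4t}{N}.
\label{static}
\end{equation}

For fixed $\sigma$ and a unit vector $v$, direct computation gives
\begin{equation}
\Var\bigl(v\cdot\nabla H_N(\sigma)\bigr)\leq L,\qquad
\Var\bigl(v\cdot\nabla^2H_N(\sigma)v\bigr)\leq L/N.
\label{var}
\end{equation}
By a union bound over $\sigma$ and over a net of the unit sphere, there is
a constant $K$ such that
$$
\Omega=\bigl\{g:\ \max_\sigma\|\nabla^2H_N(\sigma)\|\leq K\bigr\}
\quad\mbox{satisfies}\quad \p(\Omega^c)\leq e^{-N}.
$$
Here $\|\cdot\|$ is the operator norm. The set $\Omega$ is convex. The
first lemma is a discrete estimate of Bakry-\'Emery type \cite{BE}. In it
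we replace the field term in (\ref{Ham}) by $\theta\cdot\sigma$ with an
arbitrary $\theta\in\Reals^N$.

\begin{lemma}\label{Lemma1}
For $g\in\Omega$, $\theta\in\Reals^N$ and $\sigma\in\Sigma_N$, the matrix
$(\partial_jm_{t,i}(\sigma))_{i,j}$ has norm at most $e^{Lt}$, and the
covariance matrix of $\sigma(t)$ given $\sigma(0)=\sigma$ has norm at most
$Le^{Lt}$. The map $(g,\theta)\mapsto m_t(\sigma)$ is $Le^{Lt}$-Lipschitz
on $\Omega\times\Reals^N$.
\end{lemma}
{\bf Proof.}
Let $J_{ij}=\partial_i\partial_jH_N$ and $B_{ij}=\partial_i\tanh h_j$. We
have $|J_{ij}|\leq K$ and $\sum_jJ_{ij}^2\leq K^2$. By the mean value
theorem, $B_{ij}=J_{ij}\sech^2x$ for some $x$ with
$|x-h_j|\leq2|J_{ij}|$. Since $\sech^2h_j\leq4c_j$, this gives
$$
B_{ij}^2\leq LJ_{ij}^2c_j,\qquad
|B_{ij}-J_{ij}\sech^2h_j|\leq LJ_{ij}^2.
$$
The second inequality and the Schur test show that $\|B\|\leq L$. The
product rule $\partial_i(uv)=u\,\partial_iv+(\partial_iu)\,v(\sigma^{(i)})$
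gives
$$
\partial_i\LL u=\LL\partial_iu-\partial_iu
+\sum_jB_{ij}\bigl(\partial_ju-2\sigma_i\partial_i\partial_ju\bigr).
$$
Also, $\LL(v^2)=2v\LL v+4\sum_jc_j(\partial_jv)^2$. Therefore, for
$u=P_tf$,
\begin{align*}
(\partial_t-\LL)|\nabla u|^2
&=-2|\nabla u|^2+2\nabla u\cdot B\nabla u
-4\sum_{i,j}\Bigl(c_j(\partial_i\partial_ju)^2
+\sigma_iB_{ij}\,\partial_iu\,\partial_i\partial_ju\Bigr)\\
&\leq2\|B\|\,|\nabla u|^2+\sum_{i,j}\frac{B_{ij}^2}{c_j}(\partial_iu)^2
\leq L|\nabla u|^2.
\end{align*}
Hence $|\nabla P_tf|^2\leq e^{Lt}P_t|\nabla f|^2$. Taking
$f=v\cdot\sigma$ with $|v|=1$ proves the first claim. The second follows
from
$$
P_t(f^2)-(P_tf)^2=4\int_0^tP_s\sum_jc_j(\partial_jP_{t-s}f)^2\,ds.
$$
Finally, denote by a dot the derivative in a unit direction in
$(g,\theta)$. By the first bound in (\ref{var}),
$\sum_j\dot h_j(\sigma)^2\leq L$ for all $\sigma$. Duhamel's formula gives
$$
|\dot P_tf|=\Bigl|\int_0^tP_s\sum_j\dot h_j\sech^2(h_j)\,
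\partial_jP_{t-s}f\,ds\Bigr|\leq Le^{Lt}.
$$
Since $\Omega$ is convex, the third claim follows.
\qed

Let $Q$ be the joint law of $g$ and a Gibbs sample $\sigma$. By a
\emph{test function} we mean a smooth even function on $\Reals$ which is
bounded together with all its derivatives.

\begin{lemma}\label{Lemma2}
Let $U=N^{-1}m_s\cdot m_t$ with $s,t\geq0$ fixed, or
$U=N^{-1}\sum_i\varphi(h_i)$ with $\varphi$ a test function. For every
$\delta>0$ there is $c>0$ such that $Q(|U-\e U|>\delta)\leq e^{-cN}$ for
large $N$.
\end{lemma}
{\bf Proof.}
Let $g^\sigma=(g_I\sigma_I)$, and let $V(g,\theta)$ be the value of $U$ at
the configuration ${\bf1}=(1,\ldots,1)$ when the disorder is $g$ and the
field is $\theta$. Multiplying all configurations coordinatewise by
$\sigma$ shows that $U=V(g^\sigma,h\sigma)$, and that $g^\sigma\in\Omega$
if and only if $g\in\Omega$. By Lemma \ref{Lemma1} and (\ref{var}), $V$ is
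$\ell$-Lipschitz on $\Omega\times\Reals^N$ with $\ell=LN^{-1/2}$. Redefine
$V$ outside this set as its largest $\ell$-Lipschitz extension. The result
is invariant under permutations of the sites, and
$U=V(g^\sigma,h\sigma)$ with probability at least $1-e^{-N}$.

Given $\sigma$, the law of $g^\sigma$ is $\pi_\theta$ with
$\theta=h\sigma$, where $\pi_\theta$ has density proportional to
$$
\exp\bigl(-|x|^2/2+H_{N}({\bf1};x,\theta)-\log Z_N(x,\theta)\bigr).
$$
The second term in the exponent is affine in $x$, and $\log Z_N$ is convex
in $x$. The Bakry-\'Emery criterion and Herbst's argument \cite{Ledoux}
then give, for every $\ell$-Lipschitz $f$ and $a\in\Reals$,
\begin{equation}
\pi_\theta\bigl(e^{a(f-\pi_\theta f)}\bigr)\leq e^{a^2\ell^2/2}.
\label{Herbst}
\end{equation}
So $U$ is within $\delta$ of
$\psi(\sigma)=\pi_{h\sigma}V(\cdot,h\sigma)$ outside an event of
exponentially small probability.

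Suppose that $\sigma$ and $\sigma'$ differ in $\kappa N$ coordinates. Then
$d\pi_{h\sigma}/d\pi_{h\sigma'}\leq e^{4|h|\kappa N}$. By (\ref{Herbst})
and Jensen's inequality, the averages of $V(\cdot,h\sigma')$ under these
two measures differ by at most $\ell(8|h|\kappa N)^{1/2}$. Also,
$|V(x,h\sigma)-V(x,h\sigma')|\leq2\ell|h|(\kappa N)^{1/2}$. Since $\psi$ is
invariant under permutations, we conclude that
$$
|\psi(\sigma)-\psi(\sigma')|\leq L|M(\sigma)-M(\sigma')|^{1/2},
\qquad M(\sigma)=N^{-1}\textstyle\sum_i\sigma_i.
$$
It remains to show that $M$ is exponentially concentrated. The limiting
free energy ${\cal F}(h)$ is convex. By Proposition \ref{PropP} it is also
an infimum of functions with second derivative at most $1$, so it is
differentiable. For $a>0$,
$$
G_N\bigl(M\geq{\cal F}'(h)+\delta\bigr)\leq
\frac{Z_N(h+a)}{Z_N(h)}\,e^{-aN({\cal F}'(h)+\delta)}.
$$
If $a$ is small, Gaussian concentration of $\log Z_N$ shows that the right
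side is at most $e^{-a\delta N/2}$ outside an event of exponentially small
probability. The lower tail is treated in the same way. Thus $U$ is
exponentially concentrated around a constant. As $U$ is bounded, this
constant can be replaced by $\e U$.
\qed

Lemma \ref{Lemma1} shows that
$N^{-1}\sigma(0)\cdot(\sigma(t)-m_t(\sigma(0)))\to0$ in probability.
Together with Lemma \ref{Lemma2} for $U=N^{-1}m_0\cdot m_t$, this proves
the first assertion of Theorem \ref{Th1}.

We now introduce the cavity construction. Consider an admissible sequence
of systems on the sites $\{0,1,\ldots,N\}$, and mark all objects related to
them by the superscript $+$. Their Hamiltonians can be written as
$$
H^+(\sigma_0,\sigma)=H_N(\sigma)+\sigma_0\,y(\sigma),\qquad
y(\sigma)=h+z(\sigma).
$$
Here the \emph{cavity system} $H_N$ has the form (\ref{Ham}) with
$\beta_{p,N}=\beta_p^+(N/(N+1))^{(p-1)/2}$, so it is admissible as well,
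and
$$
z(x)=\sum_p\beta_{p,N}\Bigl(\frac{p!}{N^{p-1}}\Bigr)^{1/2}
\sum_{|I|=p-1}g_{I\cup\{0\}}\,x_I,\qquad x\in[-1,1]^N,
$$
is independent of $H_N$. From now on $g$ is the disorder of the cavity
system. On $[-1,1]^N$, the elementary symmetric polynomial of degree $k$
equals $(\sum_ix_i)^k/k!+O(N^{k-1})$. It follows that, uniformly on the
cube,
\begin{gather}
\e z(x)z(x')=\xi'(x\cdot x'/N)+o(1),\label{z1}\\
N\,\mathrm{Cov}(\nabla z(x))=\xi_N''(|x|^2/N)\,\mathrm{Id}
+\xi_N'''(|x|^2/N)\,\frac{xx^T}{N}+O(1/N),\label{z2}
\end{gather}
where the last error is in operator norm. As in (\ref{var}), we also have
\begin{equation}
\Var(v\cdot\nabla z(x))\leq L|v|^2/N,\qquad
\Var(v\cdot\nabla^2z(x)v)\leq L|v|^4/N^2.
\label{z3}
\end{equation}
Let $\ZZ=\la\cosh y\ra\geq1$ and $\e_*[\,\cdot\,]=\e[\,\cdot\,/\ZZ]$. With
$\sigma$ drawn from $G_N$ and $y=y(\sigma)$,
\begin{equation}
\e\la f\ra^+=\frac12\,\e_*\bigl[e^{y}f(1,\sigma)+e^{-y}f(-1,\sigma)\bigr].
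\label{cav}
\end{equation}
The rates of the two systems satisfy
\begin{equation}
e^{-|D_jy|}\,c_j\leq c_j^+\leq e^{|D_jy|}\,c_j,\qquad 1\leq j\leq N.
\label{rates}
\end{equation}

The only fact about the Gibbs measure that we need beyond concentration is
the law of the local field. For generic models it is known \cite{AJ}, and
Lemma \ref{Lemma2} extends it to all models.

\begin{lemma}\label{Lemma3}
For every test function $\varphi$, we have
$\e_*[\varphi(y)\cosh y]\to\e\varphi(X_1)$.
\end{lemma}
{\bf Proof.}
Let $U=(N+1)^{-1}\sum_i\varphi(h_i^+)$. By (\ref{cav}) and symmetry, the
left side equals $\e U$. Let $H'$ be an independent Hamiltonian of the form
(\ref{Ham}) on $N+1$ sites, with no field and with coefficients $2^{-p}$
for all $p\geq2$. Consider $H^++\eps H'$, and mark the objects related to
it by $\eps$.

This model contains every $p\geq2$, so it is generic. Therefore the overlap
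array of its cavity system converges in law to the array of the Ruelle
cascade whose overlap distribution is the Parisi measure $\mu_\eps$
\cite[Section 3.7]{PanBook}. (That argument uses only the limit of the free
energy and the leading term of the covariance, so it applies to admissible
sequences.) The cavity computation of \cite[Section 3.5]{PanBook} then
gives
$$
\e\log\bigl\la e^{a\varphi(y_\eps)}\cosh y_\eps\bigr\ra_\eps
\to\Phi^a_\eps(0,h),
$$
where $\Phi_\eps^a$ solves (\ref{PDE}) for $(\xi_\eps,\mu_\eps)$ with the
terminal condition $\log\cosh+a\varphi$. The left side is convex in $a$.
The derivative of $\Phi_\eps^a$ at $a=0$ solves the backward Kolmogorov
equation of $X^\eps$ with terminal condition $\varphi$. Differentiating at
$a=0$, we get
$$
\e\la\varphi(y_\eps)\ra^+_\eps\to\e\varphi(X_1^\eps).
$$
As $\eps\to0$, we have $\mu_\eps\to\mu$ by uniqueness of the minimizer, and
so $\e\varphi(X^\eps_1)\to\e\varphi(X_1)$. The analogue of (\ref{cav})
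shows that $\e\la|y_\eps-y|\ra_\eps^+\leq L\eps$. Hence
\begin{equation}
\lim_{\eps\to0}\limsup_{N\to\infty}
\bigl|\e\la U\ra^+_\eps-\e\varphi(X_1)\bigr|=0.
\label{generic}
\end{equation}
Let $Q_\eps$ and $Q_0$ be the joint laws of all the disorder and of a
sample from the perturbed and the unperturbed Gibbs measure. By Jensen's
inequality and Gaussian integration by parts, the relative entropy of
$Q_\eps$ with respect to $Q_0$ is
$$
\e\bigl[\eps\la H'\ra^+_\eps-\log\la e^{\eps H'}\ra^+\bigr]
\leq\eps\,\e\la H'\ra_\eps^+\leq L\eps^2N.
$$
Lemma \ref{Lemma2} and the entropy inequality give
$$
Q_\eps(|U-\e U|>\delta)\leq\frac{L\eps^2N+\log2}{c(\delta)N}.
$$
Letting $N\to\infty$, $\eps\to0$ and $\delta\to0$, and using
(\ref{generic}), we get $\e U\to\e\varphi(X_1)$.
\qed

The next lemma explains how $\Gamma$ enters the problem.

\begin{lemma}\label{Lemma4}
Let $(\sigma,m)\in\Sigma_N\times[-1,1]^N$ be a random pair such that
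$(g,\sigma,m)$ is independent of $z$ and, given $g$, $\sigma$ has law $G_N$.
Let $\sigma'$ be another Gibbs sample, independent of the pair given $g$.
Suppose that, in probability,
\begin{equation}
\frac{\sigma\cdot m}{N}\to q,\qquad \frac{|m|^2}{N}\to b,\qquad
\frac{(\sigma-m)\cdot\sigma'}{N}\to0,
\label{hyp}
\end{equation}
where $b\leq q$ and $q\geq q_*$. Let
$Y=h+z(m)+\gamma\,(\xi'(q)-\xi'(b))^{1/2}$. Then
$$
\e_*[\sinh y\,\tanh Y]\to\Gamma(q),\qquad
\e_*[\cosh y\,\tanh^2Y]\to\Gamma(q).
$$
\end{lemma}
{\bf Proof.}
Let $v=\xi'(1)-\xi'(q)$, and let $\gamma'$ be another independent standard
Gaussian variable. We claim that for every continuous $F$ of at most
exponential growth,
\begin{equation}
\e_*F(y,Y)-\e_*F(Y+\sqrt v\,\gamma',Y)\to0.
\label{indep}
\end{equation}
Take further independent Gibbs samples $\sigma^1,\ldots,\sigma^n$ and set
$\ZZ_n=n^{-1}\sum_l\cosh y(\sigma^l)$. Since $\ZZ,\ZZ_n\geq1$, we have
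$\e(\ZZ^{-1}-\ZZ_n^{-1})^2\leq L/n$. So it is enough to prove
(\ref{indep}) with $\ZZ_n$ in place of $\ZZ$, for fixed $n$. Given $g$, $m$
and all the configurations, the vector
$(y-Y,Y,y(\sigma^1),\ldots,y(\sigma^n))$ is Gaussian with bounded
covariance. Its first coordinate is centered. By (\ref{z1}) and
(\ref{hyp}), the variance of this coordinate tends to $v$, and its
covariances with all other coordinates tend to zero, in probability. This
proves (\ref{indep}).

Pass to a subsequence along which the symmetrized distribution of $Y$ under
$\e_*$ converges to a finite measure $\nu$. These distributions have
uniformly Gaussian tails. Let $\nu_s$ be the symmetrized law of $X_s$, and
let $\phi_v$ be the centered Gaussian kernel of variance $v$. By
(\ref{indep}) and Lemma \ref{Lemma3},
$$
\nu_1=\cosh\cdot\,(\nu*\phi_v).
$$
On the other hand, since $q\geq q_*$, the drift of $X$ on $[q,1]$ is
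$\xi''(s)\tanh X_s$. Its transition kernel from time $q$ to time $1$ is
therefore $e^{-v/2}\phi_v(x'-x)\cosh x'/\cosh x$, and
$$
\nu_1=\cosh\cdot\,\bigl((e^{-v/2}\sech\cdot\,\nu_q)*\phi_v\bigr).
$$
Convolution with $\phi_v$ is injective on finite measures, so
$\nu_q=e^{v/2}\cosh\cdot\,\nu$. By (\ref{indep}), both quantities in the
statement converge to
$$
e^{v/2}\int\cosh x\,\tanh^2x\,d\nu(x)=\e\tanh^2X_q=\Gamma(q).
$$
The limit does not depend on the subsequence.
\qed

We turn to the lower bound. For $\lambda>0$ consider the Abel mean
$$
A_N(\lambda)=\lambda\int_0^\infty e^{-\lambda t}C_N(t)\,dt
=\int\frac{\lambda}{\lambda+\omega}\,d\rho_N(\omega).
$$
By the spectral theorem and symmetry between the sites, for any $i$,
\begin{equation}
1-A_N(\lambda)=\e\min_f\Bigl(\la(\sigma_i-f)^2\ra+\frac{\DD(f)}{\lambda}\Bigr).
\label{varA}
\end{equation}

\begin{lemma}\label{Lemma5}
Fix $\lambda>0$. If the cavity systems satisfy
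$A_N(\lambda)\to q\geq q_*$, then
$$
\limsup_{N\to\infty}\bigl(1-A^+_{N+1}(\lambda)\bigr)
\leq\Bigl(\lambda+\frac{1}{1-\Gamma(q)}\Bigr)^{-1}.
$$
\end{lemma}
{\bf Proof.}
We construct a trial function for (\ref{varA}) in the larger system. Let
$T=\log\log N$ and
$$
m=m(\sigma)=\lambda\int_0^Te^{-\lambda t}m_t(\sigma)\,dt,\qquad
U=\frac{|m|^2}{N}.
$$
We may pass to a subsequence along which
$\int\lambda^2(\lambda+\omega)^{-2}d\rho_N$ converges to some $b\leq q$.
By Lemma \ref{Lemma2}, bounded convergence and (\ref{static}), the pair
$(\sigma,m)$ satisfies (\ref{hyp}). Integration by parts in $t$ gives
$\LL m=\lambda(m-\sigma+e^{-\lambda T}m_T)$. So $N^{-1}m\cdot\LL m$ is
bounded and
\begin{equation}
-N^{-1}m\cdot\LL m\to\lambda(q-b)\quad\mbox{in probability.}
\label{mLm}
\end{equation}
Define
$$
w=\xi'(q)-\xi'(b),\qquad F(x)=\e\tanh(x+\gamma\sqrt w),\qquad
\bar y=h+z(m),
$$
and let $f=F(\bar y)$ if $g\in\Omega$ and $f=0$ otherwise. The function $f$
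does not depend on $\sigma_0$. Set $S_N=\e_*[F'(\bar y)^2\cosh y]$.

By (\ref{cav}) and Lemma \ref{Lemma4},
$\e\la(\sigma_0-\tanh Y)^2\ra^+\to1-\Gamma(q)$, where
$Y=\bar y+\gamma\sqrt w$. With respect to $\gamma$, the mean of $\tanh Y$
is $F(\bar y)$. Its variance is at least
$(\e_\gamma[\gamma\tanh Y])^2=wF'(\bar y)^2$. Therefore,
\begin{equation}
\e\la(\sigma_0-f)^2\ra^+\leq1-\Gamma(q)-wS_N+o(1).
\label{L2part}
\end{equation}
We will show that the gain $wS_N$ pays for the Dirichlet form:
\begin{equation}
\e\,\DD^+(f)\leq\lambda wS_N+o(1).
\label{Dpart}
\end{equation}

Write $\tO(x)$ for a quantity bounded by $Lx(\log N)^L$. By (\ref{rates}),
for $g\in\Omega$,
\begin{equation}
\DD^+(f)\leq\frac{1}{2\ZZ}\Bigl\la\cosh y\sum_{j\leq N}
e^{|D_jy|}c_j(D_jf)^2\Bigr\ra.
\label{D1}
\end{equation}
Fix $g\in\Omega$ and $\sigma$, so that only $z$ is random. By Lemma
\ref{Lemma1}, the matrix with columns $D_jm$ has norm $\tO(1)$. In
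particular, $|D_jm|=\tO(1)$. By (\ref{z3}), $D_jy$ and $D_j\bar y$ are
centered Gaussian variables with standard deviation $\tO(N^{-1/2})$, and
$D_j\bar y-\nabla z(m)\cdot D_jm$ is one with standard deviation
$\tO(N^{-1})$. As $F'$ and $F''$ are bounded, we get, in $L^2$,
$$
e^{|D_jy|}(D_jf)^2=F'(\bar y)^2\bigl(\nabla z(m)\cdot D_jm\bigr)^2
+\tO(N^{-3/2}).
$$
Thus the sum in (\ref{D1}) equals
$F'(\bar y)^2\,\nabla z(m)\cdot\Pi\,\nabla z(m)+\tO(N^{-1/2})$ in $L^2$,
where
$$
\Pi=\sum_jc_j\,D_jm\,(D_jm)^T,\qquad\|\Pi\|=\tO(1).
$$
By (\ref{z2}), the Gaussian quadratic form
$\nabla z(m)\cdot\Pi\,\nabla z(m)$ has mean
$N^{-1}\xi_N''(U)\tr\Pi+\tO(N^{-1})$ and variance $\tO(N^{-1})$. Moreover,
$$
\tr\Pi=\sum_jc_j|D_jm|^2=N\LL U-2\,m\cdot\LL m.
$$
Averaging (\ref{D1}) over $z$, we obtain
\begin{equation}
\e\,\DD^+(f)\leq\e\,1_\Omega\Bigl\la V\Bigl(\frac12\LL U
-\frac{m\cdot\LL m}{N}\Bigr)\Bigr\ra+o(1),\qquad
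V=\xi_N''(U)\,\e_z\frac{F'(\bar y)^2\cosh y}{\ZZ}.
\label{D2}
\end{equation}
On $\Omega$ the term with $\LL U$ is negligible. Indeed,
$D_jU=N^{-1}(2m\cdot D_jm+|D_jm|^2)$, so $\DD(U)=\tO(N^{-1})$. The bounds
on $D_jy$, $D_j\bar y$ and $D_jU$ give $D_jV=\tO(N^{-1/2})$, so
$\DD(V)=\tO(1)$. Hence
$$
|\la V\LL U\ra|\leq\bigl(\DD(V)\DD(U)\bigr)^{1/2}=\tO(N^{-1/2}).
$$
Since $V$ is bounded, (\ref{mLm}) and (\ref{D2}) now give
$$
\e\,\DD^+(f)\leq\lambda(q-b)\,\xi''(b)\,S_N+o(1).
$$
The function $\xi'$ is convex on $[0,1]$, so $(q-b)\xi''(b)\leq w$. This
proves (\ref{Dpart}).

Finally, use the trial function $(1-\kappa)f+\kappa\sigma_0$ in
(\ref{varA}). Since $f$ and $\sigma_0$ depend on disjoint sets of spins,
its Dirichlet form is $(1-\kappa)^2\DD^+(f)+\kappa^2\DD^+(\sigma_0)$. By
(\ref{L2part}) and (\ref{Dpart}),
$$
1-A^+_{N+1}(\lambda)\leq(1-\kappa)^2(1-\Gamma(q))+\frac{\kappa^2}{\lambda}+o(1).
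$$
Minimizing over $\kappa$ completes the proof.
\qed

Let $\underline A(\lambda)$ be the infimum of $\liminf A_N(\lambda)$ over
all admissible sequences. By a diagonal argument it is attained. For
$\lambda<\lambda'$ we have
$A_N(\lambda)\leq A_N(\lambda')\leq(\lambda'/\lambda)A_N(\lambda)$, so
$\underline A$ is continuous. Taking $f=\sigma_i$ in (\ref{varA}) gives
$\underline A(\lambda)\geq1-1/\lambda$.

Suppose that $\underline A(\lambda)\geq q_d$. Choose an admissible sequence
with $A^+_{N+1}(\lambda)\to\underline A(\lambda)$ and
$A_N(\lambda)\to q$. Then $q\geq\underline A(\lambda)\geq q_*$. Lemma
\ref{Lemma5} and the monotonicity of $\Gamma$ give
\begin{equation}
1-\underline A(\lambda)\leq
\Bigl(\lambda+\frac{1}{1-\Gamma(\underline A(\lambda))}\Bigr)^{-1}.
\label{key}
\end{equation}
Since $\Gamma(q_d)=q_d$, this rules out $\underline A(\lambda)=q_d$. But
$\underline A$ is continuous and exceeds $q_d$ for large $\lambda$.
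Therefore $\underline A(\lambda)>q_d$, and (\ref{key}) holds, for every
$\lambda>0$. As $A_N(\lambda)\leq\lambda t+C_N(t)$, letting
$\lambda\to0$ shows that along every admissible sequence
\begin{equation}
\liminf_{N\to\infty}C_N(t)\geq q_d\quad\mbox{for all }t\geq0.
\label{lower}
\end{equation}

For the upper bound, let $\overline C(t)$ be the supremum of
$\limsup C_N(t)$ over all admissible sequences, and let
$q_\infty=\lim_{t\to\infty}\overline C(t)$.

\begin{lemma}\label{Lemma6}
For every $t>0$, we have $q_\infty\leq\Gamma(\overline C(2t))$.
\end{lemma}
{\bf Proof.}
Fix $s>0$ and $a\geq1$. Choose an admissible sequence with
$C^+_{N+1}(s)\to\overline C(s)$ and $C_N(2t)\to q$. By (\ref{lower}),
$q_*\leq q\leq\overline C(2t)$. Let $(\tau,\sigma)$ be the states at times
$0$ and $t$ of the stationary dynamics of the \emph{cavity} system, which
is independent of $z$. Set
$$
m=m_t(\tau),\qquad y=y(\sigma),\qquad Y=h+z(m),\qquad v=\xi'(1)-\xi'(q).
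$$
Let $\tilde\sigma$ be a copy of $\sigma$, independent of it given
$(g,\tau)$. By Lemmas \ref{Lemma1} and \ref{Lemma2}, each of $|m|^2/N$,
$\sigma\cdot m/N$ and $\sigma\cdot\tilde\sigma/N$ converges to $q$ in
probability. Together with (\ref{static}), this gives (\ref{hyp}) with
$b=q$. It also gives
\begin{equation}
\e\Bigl(\e\bigl[e^{\pm y}\,\big|\,g,z,\tau\bigr]-e^{v/2}e^{\pm Y}\Bigr)^2\to0.
\label{ergodic}
\end{equation}
To see this, expand the square and average over $z$ using (\ref{z1}). The
two squared terms and the product all have expectations converging to
$\exp(\pm2h+\xi'(1)+\xi'(q))$.

Let $f=P_s^+\sigma_0$ and $f_\pm=f(\pm1,\cdot)$. Then $|f|\leq1$ and, by
the spectral theorem, $\DD^+(f)\leq1/s$. We will show that $f_\pm(\sigma)$
are both close to one function of $\tau$. Keeping only the site $0$ in
$\DD^+(f)$ gives
\begin{equation}
\e_*\frac{(f_+(\sigma)-f_-(\sigma))^2}{4\cosh y}\leq\frac1s.
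\label{site0}
\end{equation}
Keeping only the other sites, with $\sigma_0=1$, gives
\begin{equation}
\frac14\,\e_*\Bigl[e^{y}\sum_{j\leq N}c_j^+(1,\sigma)(D_jf_+)^2\Bigr]
\leq\frac1s.
\label{sitej}
\end{equation}
Define the functions $\chi=\min(1,(2-|y(\cdot)|/a)_+)$ and $u=\chi f_+$ on
$\Sigma_N$. We have
$$
|D_ju|\leq\min\bigl(\chi(\sigma),\chi(\sigma^{(j)})\bigr)|D_jf_+|
+|D_jy|/a.
$$
If the minimum is positive, then $|y(\sigma)|$ and $|y(\sigma^{(j)})|$ are
at most $2a$, and (\ref{rates}) gives $c_j\leq e^{6a}e^yc_j^+$. Also,
$\e\sum_j(D_jy)^2\leq L$ by (\ref{z3}). So (\ref{sitej}) and (\ref{move})
imply
$$
\e_*\bigl(u(\sigma)-u(\tau)\bigr)^2\leq2t\,\e_*\DD(u)
\leq Lt\Bigl(\frac{e^{6a}}{s}+\frac1{a^2}\Bigr).
$$
On the event $|y|\leq a$ we have $u(\sigma)=f_+(\sigma)$, and the
complement has probability at most $L/a^2$. Using (\ref{site0}), we get
$$
\e_*\bigl(f_\pm(\sigma)-u(\tau)\bigr)^2\leq\delta:=
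L(1+t)\Bigl(\frac{e^{6a}}{s}+\frac1{a^2}\Bigr),
$$
where $L$ does not depend on $s$, $t$ or $a$.

Since $C^+_{N+1}$ is nonincreasing,
$$
C^+_{N+1}(s)\leq2C_{N+1}^+(s)-C^+_{N+1}(2s)=\e\la2\sigma_0f-f^2\ra^+.
$$
We use (\ref{cav}), the Cauchy-Schwarz inequality and then
(\ref{ergodic}), noting that $u(\tau)$ and $\ZZ$ are functions of
$(g,z,\tau)$:
\begin{align*}
C^+_{N+1}(s)
&\leq\e_*\bigl[2u(\tau)\sinh y-u(\tau)^2\cosh y\bigr]+L\sqrt\delta\\
&=\e_*\bigl[\bigl(2u(\tau)\tanh Y-u(\tau)^2\bigr)\cosh y\bigr]
+L\sqrt\delta+o(1)\\
&\leq\e_*[\cosh y\,\tanh^2Y]+L\sqrt\delta+o(1).
\end{align*}
By Lemma \ref{Lemma4},
$\overline C(s)\leq\Gamma(q)+L\sqrt\delta
\leq\Gamma(\overline C(2t))+L\sqrt\delta$. It remains to let $s\to\infty$
and then $a\to\infty$.
\qed

Letting $t\to\infty$ in Lemma \ref{Lemma6} gives
$q_\infty\leq\Gamma(q_\infty)$, so $q_\infty\leq q_d$. Together with
(\ref{lower}), this proves Theorem \ref{Th1}.

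\medskip\noindent
{\bf Proof of Corollary \ref{Cor}.}
For $h=0$ and the measure $\delta_0$, the function (\ref{Gamma}) equals
$\Gamma_0$. If $q_d=0$, then $\mu=\delta_0$ and so $\Gamma_0(q)<q$ on
$(0,1]$. Conversely, if this inequality holds, then $\mu=\delta_0$ by
Proposition \ref{PropP}, and $q_d=0$.

In the pure model with $p\geq3$, the function $\Gamma_0$ increases with
$\beta$, and $\Gamma_0(q)=O(q^2)$ locally uniformly in $\beta$. So the
smallest value $\beta_d$ exists, and $\Gamma_0(q)\leq q$ on $[0,1]$ at
$\beta=\beta_d$. At this value
$\int_0^q\xi''(s)(\Gamma_0(s)-s)\,ds<0$ for all $q\in(0,1]$. The inequality
persists for $\beta$ near $\beta_d$, by the bound $O(q^2)$ for small $q$
and by continuity for the other $q$. Proposition \ref{PropP} then gives
$\mu=\delta_0$.
\qed

\section{Proof of Theorem \ref{Th2}.}

Let $\xi(x)=\beta^2x^2/2$. By Theorem \ref{Th1}, we need to show that
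$q_d=q_*$. Proposition \ref{PropP} gives $\Gamma(q_*)=q_*$ and
$\int_{q_*}^q(\Gamma(s)-s)\,ds\leq0$ for $q>q_*$. Hence
\begin{equation}
\Gamma'(q_*)\leq1.
\label{slope}
\end{equation}
On $[q_*,1]$ the generator of $X$ is
$\beta^2(\frac12\partial_x^2+\tanh x\,\partial_x)$. By It\^o's formula,
$\Gamma$ is smooth there and
\begin{equation}
\Gamma'(s)=\beta^2\,\e\sech^4X_s,\qquad
\Gamma''(s)=\beta^4\,\e\bigl(4\sech^4X_s-6\sech^6X_s\bigr).
\label{derivs}
\end{equation}
The case $h=0$ follows from (\ref{slope}) and the next lemma.

\begin{lemma}\label{Lemma7}
If $h=0$, then $\Gamma''(s)<0$ for $s\in(q_*,1]$.
\end{lemma}
{\bf Proof.}
Let $B=\beta W$. By (\ref{PDE}),
$$
d\Phi(r,B_r)=\Phi_x\,dB_r-\tfrac12\beta^2\mu([0,r])\Phi_x^2\,dr.
$$
So, by Girsanov's theorem, the law of $X$ on $[0,s]$ has density
$$
\exp\int_0^s\mu([0,r])\,d\Phi(r,B_r)
=\exp\Bigl(\Phi(s,B_s)-\int\Phi(r,B_r)\,d\mu(r)\Bigr)
$$
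with respect to the law of $B$. Since $\Phi(s,x)-\log\cosh x$ does not
depend on $x$, the density of $X_s$ is $w(x)\cosh x$, where $w(x)$ is a
constant multiple of
$$
e^{-x^2/(2\beta^2s)}\,\e\exp\Bigl(-\int\Phi\bigl(r,\tfrac rs\,x+B^0_r\bigr)\,
d\mu(r)\Bigr)
$$
and $B^0$ is the bridge of $B$ on $[0,s]$. Each $\Phi(r,\cdot)$ is even and
convex. Pr\'ekopa's theorem, applied to finite sums approximating the
integral, shows that $w$ is even and log-concave. Hence $w$ is positive and
nonincreasing in $|x|$.

The function $k=4\sech^3-6\sech^5$ is negative on an interval
$(-x_0,x_0)$ and nonnegative outside it. Its integral is
$4\cdot\frac\pi2-6\cdot\frac{3\pi}{8}=-\frac\pi4$. By (\ref{derivs}),
$$
\Gamma''(s)=\beta^4\int w(x)k(x)\,dx\leq\beta^4w(x_0)\int k(x)\,dx<0.
$$
\qed

For $h\neq0$ we may assume by symmetry that $h>0$. Then $\Gamma(0)>0$, so
$q_*>0$. The following is Theorem 2.3 of \cite{Lo2} with $m_0=1$, combined
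with the differentiation formulas in Lemma 2.1 there.

\begin{proposition}\label{PropL}(Lopatto)
In the SK model with $h>0$, if $s\in(q_*,1)$,
$\Gamma(s)\leq s\Gamma'(s)$ and $\Gamma''(s)=0$, then $\Gamma'''(s)>0$.
\end{proposition}

We apply it in the way it is used in \cite{Lo2} to exclude gaps in the
support. Suppose that $q_d>q_*$, and let $n(s)=\Gamma(s)-s\Gamma'(s)$. By
(\ref{slope}), $n(q_*)\geq0$. Since $q_d$ is the largest fixed point,
$\Gamma'(q_d)\leq1$ and $n(q_d)\geq0$. Also,
$$
\int_{q_*}^{q_d}\frac{n(s)}{s^2}\,ds
=\frac{\Gamma(q_*)}{q_*}-\frac{\Gamma(q_d)}{q_d}=0.
$$
So $n$ attains a nonpositive minimum at some $s\in(q_*,q_d)$. At this point
$n'(s)=-s\Gamma''(s)=0$ and $n''(s)=-s\Gamma'''(s)\geq0$. This contradicts
Proposition \ref{PropL} and proves Theorem \ref{Th2}.

\section{Proof of Theorem \ref{Th3}.}

Write $a=\underline A(\lambda)$. We have shown that $a>q_d$, so
$\Gamma(a)<a$. The inequality (\ref{key}) can be rearranged as
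$$
a-\Gamma(a)\geq\lambda(1-a)(1-\Gamma(a))\geq\lambda(1-a)^2.
$$
By It\^o's formula, $\Gamma$ has a bounded second derivative on $[q_*,1]$.
If $\Gamma'(q_d)=1$, then $a-\Gamma(a)\leq L(a-q_d)^2$, and therefore
$a-q_d\geq L^{-1}\sqrt\lambda\,(1-a)$. One of the numbers $a-q_d$ and $1-a$
is at least $(1-q_d)/2$. In both cases $a-q_d\geq c\sqrt\lambda$ for
$\lambda\leq1$. Since
$$
\int_0^\infty e^{-\lambda t}\bigl(C_N(t)-q_d\bigr)\,dt
=\frac{A_N(\lambda)-q_d}{\lambda},
$$
the bound in the theorem follows.

In the SK model, if $\mu$ is not a point mass, then its support is a
nondegenerate interval. This is proved in \cite{Lo1} for $h=0$ and in
\cite[Theorem 1.1]{Lo2} for $h>0$. On this interval $\Gamma(q)=q$, so
$\Gamma'(q_*)=1$, and $q_d=q_*$ by the previous section. In the pure
$p$-spin model at $\beta=\beta_d$ we have $\Gamma(q)=\Gamma_0(q)\leq q$,
with equality at the interior point $q_d$. So $\Gamma'(q_d)=1$ there as
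well.
\qed

We close with two comments on the scope of the results. By (\ref{varA}),
the limit (\ref{main}) is the same for every reversible single spin
dynamics whose rates are within a constant factor of $c_j$, such as the
Metropolis dynamics. On the other hand, we have not shown that $C_N(t)$
converges for a fixed $t$, and we have not determined the behavior on time
scales that grow with $N$. When $q_d>q_*$ and $\Gamma'(q_d)<1$, one expects
the overlap to stay near $q_d$ for an exponentially long time, and the free
energy of the system coupled by its overlap is the natural tool for that
question.

\end{document}
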